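\documentclass[a4paper,12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Thm}[Lemma]{Theorem}
\newtheorem{Cor}[Lemma]{Corollary}
\newtheorem{Prop}[Lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{Defn}[Lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\bk}{\mathbf k}
\newcommand{\ba}{\mathbf a}
\newcommand{\bG}{\mathbf G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}

\begin{document}

\title{The Gouv\^ea--Mazur problem for Hilbert modular forms at a split prime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\scshape Abstract.\ }
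Let $F$ be a totally real field of degree $d$ in which a prime $p\ge5$ splits completely. We show that the multiplicity of a slope $\alpha$ in the automorphic forms on a totally definite quaternion algebra over $F$ depends only on the $d$ weights modulo $2(p-1)p^m$, where $m=O(\alpha(\log\alpha)^d)$. For even $d$ this applies to all Hilbert cusp forms with trivial central character. The earlier bounds are polynomials in $\alpha$ whose degree grows with $d$. No condition on residual Galois representations is needed. The proof splits the forms of small slope, by integral Hecke projectors, into pieces of dimension $O((\log\alpha)^d)$.

\section{Introduction}

Let $F$ be a totally real field of degree $d$ and let $p\ge5$ be a prime which splits completely in $F$. Let $D$ be a totally definite quaternion algebra over $F$ which is split above $p$. We fix an arbitrary level away from $p$ and take Iwahori level at $p$. A \emph{weight} is a tuple $\bk=(k_1,\dots,k_d)$ of even non-negative integers. Let $S_\bk$ be the space of $\CC_p$-valued automorphic forms on $D^\times/F^\times$ of this level and of classical weight $(k_1+2,\dots,k_d+2)$. It carries Hecke operators $U_1,\dots,U_d$, one for each prime above $p$. Let $S_\bk^\alpha$ be the sum of the generalized eigenspaces of $U=U_1\cdots U_d$ for the eigenvalues of valuation $\alpha$.

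The \emph{Gouv\^ea--Mazur exponent} $m(\alpha)$ is the least integer $m\ge0$ such that
$$
\dim S_\bk^\alpha=\dim S_{\bk'}^\alpha
$$
whenever $\bk\equiv\bk'$ modulo $2(p-1)p^m$ and all $k_i,k_i'$ exceed $\alpha-1$. The factor $2$ appears because the central character is trivial, so that the weight coordinates are the $k_i/2$. In this paper we study the growth of $m(\alpha)$.

\subsection*{Upper bounds}

\begin{Thm}\label{Th-main}
There is a constant $C$, depending only on $D$, $p$, and the level, such that for all $\alpha\ge0$ we have
$$
m(\alpha)\le C\,(\alpha+1)\,(\log(\alpha+2))^d .
$$
\end{Thm}

\begin{Cor}\label{Co-Hilbert}
Assume that $d$ is even, and let $\mathfrak n$ be an ideal prime to $p$. Then the same bound holds for the spaces of Hilbert cusp forms of level $\Gamma_0(\mathfrak np)$ with trivial central character.
\end{Cor}

\noindent
Both are proved in Subsection \ref{Se-constancy}, in fact for every cocompact lattice in $\PGL_2(\QQ_p)^d$.

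For elliptic modular forms, Gouv\^ea and Mazur \cite{GM} conjectured that the analogous exponent is at most $\lceil\alpha\rceil$. Coleman \cite{Co} proved that it is finite, and Wan \cite{Wa} gave a quadratic bound. Buzzard and Calegari \cite{BC} disproved the original conjecture, but a linear bound is still expected; see \cite[Conj.~1.18]{LTXZ}. Such a bound is known for $p\ge11$ after localization at an irreducible residual representation which is reducible and very generic at $p$, by \cite{LTXZ} and \cite{Re}. This rests on the ghost conjecture of Bergdall and Pollack \cite{BP}; see also \cite{Wg} for non-generic cases of that conjecture.

For $d\ge2$, local constancy was proved by Pande \cite{Pa}, following a method of Buzzard \cite{Bu1}, and Mahnkopf \cite{Ma} treated more general groups. Their bounds are polynomials whose degree grows with $d$. Indeed, there can be about $\alpha^d$ slopes below $\alpha$, and then a comparison of Newton polygons requires a precision of order $\alpha^{d+1}$. Theorem \ref{Th-main} replaces the exponent $d+1$ by $1+o(1)$. We do not remove the logarithmic factor, and we do not treat $p\le3$ or primes which are not split. The slopes near the boundary of weight space are studied in the same setting in \cite{RZ}.

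\subsection*{Integral decompositions}

The space $S_\bk$ is a finite sum of spaces $S_\bk(\Gamma)$ attached to cocompact lattices $\Gamma$ in $\bG=\PGL_2(\QQ_p)^d$. These spaces and their norms are defined in Section \ref{Se-prelim}. Theorem \ref{Th-main} is deduced from the following result.

\begin{Thm}\label{Th-blocks}
There is a constant $C_p$, depending only on $p$, with the following property. Let $\Gamma$ be torsion free, let $r=\#(\Gamma\backslash\bG/\PGL_2(\ZZ_p)^d)$, and let $\alpha\ge0$. If all $k_i$ are sufficiently large in terms of $p$ and $\alpha$, then there is a decomposition
$$
S_\bk(\Gamma)=S^{(0)}\oplus S^{(1)}\oplus\cdots\oplus S^{(h)}
$$
such that:

\smallskip
(a) The projectors have norm at most $1$ and lie in $\QQ_p[U_1,\dots,U_d]$.

\smallskip
(b) The norm of $U$ on $S^{(0)}$ is less than $p^{-\alpha}$.

\smallskip
(c) For $\nu\ge1$ we have $\dim S^{(\nu)}\le r_\alpha:=r\,(C_p\log(\alpha+2))^d$.
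\end{Thm}

\begin{Cor}\label{Co-denom}
If $S_\bk^\alpha\ne0$ for some weight $\bk$, then the denominator of $\alpha$ is $O((\log(\alpha+2))^d)$.
\end{Cor}

Theorem \ref{Th-blocks} is proved in Subsection \ref{Se-blocks}. It does not suffice to treat one prime above $p$ at a time, because the other primes multiply the number of forms by about $\alpha^{d-1}$. We show instead that suitable spectral projectors of $U_i$ are congruent, outside short windows, to projectors onto monomials in the $i$-th variable. Statements of this kind for different $i$ can be combined.

The main difficulty arises when $k_i$ is $p$-adically very close to an integer $\ell$ of size about $\alpha$. Then a positive proportion of the relevant eigenvalues of $U_i$ lie near $\pm p^{\ell/2}$, and slopes do not separate them. We separate them by small discs around these two points.

Two ingredients come from earlier work. The rank drop of truncations of $U_i$ at classical weights, which explains the zeros of the ghost series of \cite{BP}, is a central tool in \cite{LTXZ}. Lemma \ref{Le-Q} (a) is a variant of the halo estimate of Liu, Wan, and Xiao \cite{LWX}, and as in \cite{LWX} we show that it is sharp by specializing to a classical weight with character. We apply these tools to a matrix which is independent of $\Gamma$. Its determinant can then be computed up to a unit, with no genericity assumption.

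\bigskip
{\it Terminology.} We normalize $v(p)=1$ and $|p|=p^{-1}$, and we fix $p^{1/2}\in\CC_p$. For $c\in\ZZ_p^\times$ we write $c=\omega(c)\langle c\rangle$, where $\omega$ is the Teichm\"uller character. A bar denotes reduction modulo elements of norm less than $1$. For an integer $j\ge0$ we put $j^\flat=\lfloor j/p\rfloor$, so that $v(j!/j^\flat!)=j^\flat$.

\section{Preliminaries}\label{Se-prelim}

\subsection{Overconvergent forms}

We recall the standard definitions; see \cite[Part III]{Bu2}. For $g\in\GL_2(\QQ_p)$ let $\det_0g=p^{-v(\det g)}\det g$. For even $k\ge0$ we put
$$
(f|_kg)(z)=({\det}_0\,g)^{-k/2}(g_{21}z+g_{22})^kf\Big(\frac{g_{11}z+g_{12}}{g_{21}z+g_{22}}\Big).
$$
This is a right action on polynomials of degree at most $k$. Let $\tilde I\subset\GL_2(\ZZ_p)$ be defined by $p\mid g_{21}$, and let $I$ be its image in $\PGL_2(\ZZ_p)$.

Let $\cA$ be the Banach space over $\CC_p$ with orthonormal basis $e_j=p^{j/2}z^j$, $j\ge0$. The same formula defines an isometric action of $I$ on $\cA$. For $g\in I$, the vector $e_j|_kg$ is congruent modulo $p^{1/2}$ to a unit multiple of $e_j$. Let $\cA_d$ be the completed tensor product of $d$ copies of $\cA$, with variables $z_1,\dots,z_d$.

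For a cocompact lattice $\Gamma\subset\bG$ let
$$
S^\dagger_\bk(\Gamma)=\{\varphi:\Gamma\backslash\bG\to\cA_d\mid\varphi(xg)=\varphi(x)|_\bk\,g\text{ for }g\in I^d\},
$$
with the supremum norm. The subspace $S_\bk(\Gamma)$ consists of those $\varphi$ whose values have degree at most $k_i$ in each $z_i$. If $\tilde I\,\mathrm{diag}(p,1)\tilde I=\bigsqcup_t\tilde Ig_t$ in the $i$-th factor, then
$$
(U_i\varphi)(x)=\sum_t\varphi(xg_t^{-1})|_\bk\,g_t .
$$
The $U_i$ commute, have norm at most $1$, and preserve $S_\bk(\Gamma)$. Their product $U$ is compact.

Until Theorem \ref{Th-lattice} we assume that $\Gamma$ is torsion free, and we omit it from the notation. Let $\xi_0,\dots,\xi_p\in\SL_2(\ZZ_p)$ represent $\PGL_2(\ZZ_p)/I$. If $x$ runs through representatives of $\Gamma\backslash\bG/\PGL_2(\ZZ_p)^d$, then the elements $x\cdot(\xi_{s_1},\dots,\xi_{s_d})$ represent $\Gamma\backslash\bG/I^d$. Evaluation at these elements gives an isometry
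\begin{equation}\label{Eq-ident}
S_\bk^\dagger\cong\cA_d^{\,r(p+1)^d}.
\end{equation}

\subsection{A factorization of $U_i$}

We fix $i$ and write $k=k_i$ and $z=z_i$. The word \emph{degree} refers to this variable.

Let $\kappa$ be a variable on the disc $|\kappa|<p^{3/4}$. For $c\in\ZZ_p^\times$ and a power series $h$ without constant term we put $(c+h)^\kappa=\omega(c)^k\langle c\rangle^\kappa(1+h/c)^\kappa$. For $s\ne t$ in $\{0,\dots,p\}$ let $g=\xi_t^{-1}\xi_s$. Then $c_{st}=g_{21}$ is a unit; it is the determinant of the first columns of $\xi_t$ and $\xi_s$. We define square matrices $M_{ab}(\kappa)$ of size $p+1$ with zero diagonal by
\begin{equation}\label{Eq-M}
\sum_{a\ge0}(M_{ab})_{st}\,x^a=(g_{21}-g_{22}x)^\kappa\Big(\frac{g_{11}-g_{12}x}{g_{21}-g_{22}x}\Big)^b .
\end{equation}
Let $M=(M_{ab})_{a,b\ge0}$ and $V=(p^{(a+b)/2}M_{ab})_{a,b\ge0}$. For $\kappa\in\ZZ_p$ the entries of $M$ lie in $\ZZ_p$, and we view $V(\kappa)$ as an operator on $\cA^{p+1}$ in the basis $(e_j)$. Let $w=\left(\begin{smallmatrix}0&-1\\p&0\end{smallmatrix}\right)$. For an integer $\ell\ge0$ with $\ell\equiv k$ modulo $p-1$, the definition says that
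\begin{equation}\label{Eq-V}
(V(\ell)f)_s=\sum_{t\ne s}f_t|_\ell\,\xi_t^{-1}\xi_sw .
\end{equation}
An operator on $\cA^{p+1}$ acts on \eqref{Eq-ident} through the variable $z_i$ and the index $s_i$.

For such $\ell$ let $\Pi$ be the projector onto the monomials of degree at most $\ell$, and let $A_0f=(\Pi f)|_\ell\,w$. Thus $A_0e_j=\pm p^{\ell/2}e_{\ell-j}$ for $j\le\ell$, and $A_0^2=p^\ell\Pi$. On vectors of degree at most $\ell$ in $\cA^{p+1}$ we have
\begin{equation}\label{Eq-R}
V(\ell)=A_0(R-1),\qquad\text{where}\quad(Rf)_s=\Big(\sum_tf_t|_\ell\,\xi_t^{-1}\Big)\Big|_\ell\,\xi_s .
\end{equation}
The operator $R$ has rank $\ell+1$.

\begin{Lemma}\label{Le-B}
(a) We have $U_i=BV(k)$, where $B$ is an isometric automorphism whose reduction $\bar B$ preserves the grading by the exponents of $z_1,\dots,z_d$.

\smallskip
(b) For $\ell$ as above there is another such automorphism $B_0$, with $\|B-B_0\|\le|k-\ell|$, which preserves the image of $\Pi$ and satisfies $(B_0A_0)^2=p^\ell\Pi$.
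\end{Lemma}

\begin{proof}
The elements $\xi_t^{-1}\xi_sw$ with $t\ne s$ can serve as the $g_t$. Hence, if $y$ runs through the representatives used in \eqref{Eq-ident}, then $V(k)\varphi$ is the tuple of values $(U_i\varphi)(yw)$. As $w$ normalizes $I$, the $yw$ form a second set of representatives. Let $B$ be the operator which expresses the values at the $y$ through the values at the $yw$. It is a permutation of the coordinates combined with the action of elements of $I^d$. This proves (a).

We define $B_0$ in the same way, but in the $i$-th factor we use the action of weight $\ell$ twisted by the character $(\omega\circ\det_0)^{(\ell-k)/2}$, which has order at most $2$. The two actions of $g\in I$ differ by the factor $\langle\det g\rangle^{(\ell-k)/2}(g_{21}z+g_{22})^{k-\ell}$. This factor is within $|k-\ell|$ of $1$, because $1/2>1/(p-1)$. On the image of $\Pi$, the operator $B_0A_0$ is the Atkin--Lehner operator $\varphi\mapsto\varphi(\,\cdot\,w^{-1})|_\ell\,w$ for the twisted action. Its square is $p^\ell$.
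\end{proof}

\begin{Lemma}\label{Le-standard}
(a) If $\alpha<k_i+1$ for all $i$, then the slope $\alpha$ part of $S_\bk^\dagger$ lies in $S_\bk$.

\smallskip
(b) If $\Pi_\bk$ is the projector onto the monomials which span $S_\bk$, then $\|U-U\Pi_\bk\|\le p^{-\min k_i/2}$.

\smallskip
(c) If $\bk\equiv\bk'$ modulo $2(p-1)p^m$, then the actions of an element of $I^d$ in these two weights differ by an operator of norm at most $p^{-m}$. The same holds for $U$.
\end{Lemma}

\begin{proof}
We have $|V_{ab}(k)|\le p^{-(a+b)/2}$. Hence $U$ has norm at most $p^{-k_i-1}$ on the quotient by the forms of degree at most $k_i$ in $z_i$, which gives (a). The same estimate gives (b). The first assertion of (c) is checked as in the previous proof. The second follows because the action of $\mathrm{diag}(p,1)$ is independent of the weight.
\end{proof}

\section{A determinant formula}\label{Se-det}

In this section and the next we fix a positive integer $N=pn$ divisible by $p$. The subscripts $<$ and $>$ refer to the degrees $j<N$ and $j\ge N$. For $1\le\rho<p^{3/4}$ in $p^\QQ$ let $|\cdot|_\rho$ be the Gauss norm of radius $\rho$ on meromorphic functions of $\kappa$.

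Let $\cL_N$ be the set of integers $\ell\equiv k$ modulo $p-1$ with
$$
(p+1)n<\ell+1<(p+1)N.
$$
As $\ell+1$ is odd, the number $u(\ell)=|\ell+1-2N|$ is positive. We call $\ell\in\cL_N$ a \emph{right} weight if $\ell+1>2N$ and a \emph{left} weight otherwise. There are $N$ right weights and $n$ left weights. We put
$$
\mu(\ell)=\begin{cases}(p+1)N-(\ell+1)&\text{for right weights,}\\ p(\ell+1)-(p+1)N&\text{for left weights.}\end{cases}
$$

We begin with a change of basis. For each $t$ let $\theta_t\in\ZZ_p[z]$ be the monic polynomial whose roots are the $p$ numbers $g_{11}/g_{21}$ for $g=\xi_t^{-1}\xi_s$, $s\ne t$. These are distinct modulo $p$, so $\theta_t\equiv z^p-z$ modulo $p$. Let $Q$ be the upper unitriangular matrix which in the $t$-th component sends $z^b$ to $\theta_t^{b^\flat}z^{b-pb^\flat}$. Let $\epsilon=(p-1)^{-2}$.

\begin{Lemma}\label{Le-Q}
(a) We have $|(MQ)_{ab}|_\rho\le\rho^{a-b^\flat}|b^\flat!/a!|$.

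\smallskip
(b) The matrices $Q^{\pm1}$ are integral, and $|(Q^{\pm1})_{ab}|\le p^{\epsilon(b-a)}|b^\flat!/a^\flat!|$.
\end{Lemma}

\begin{proof}
The substitution in \eqref{Eq-M} turns $\theta_t$ into an element of $x\ZZ_p[[x]]$. Thus an entry of $(MQ)_{ab}$ is $c_{st}^\kappa$ times a $\ZZ_p$-linear combination of the $\binom\kappa j$ with $j\le a-b^\flat$. For such $j$ we have $|\binom\kappa j|_\rho=\rho^j/|j!|$, and $j!$ divides $a!/b^\flat!$. This proves (a).

Write $\theta_t=z^p-z+p\psi$ with $\deg\psi<p$. Then $\theta_t^{b^\flat}z^{b-pb^\flat}$ is a sum of terms
$$
\frac{b^\flat!}{l_0!\,l_1!\,l_2!}\,z^{pl_0}(-z)^{l_1}(p\psi)^{l_2}z^{b-pb^\flat}.
$$
If $z^a$ occurs in such a term, then $l_0\le a^\flat$ and $(p-1)l_1\le b-a$. Hence $v(l_1!)\le\epsilon(b-a)$, while $p^{l_2}/l_2!$ is integral. This gives the estimate for $Q$. The unitriangular matrices which satisfy it form a group.
\end{proof}

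We put
$$
E_0=(p+1)\sum_{j<N}j^\flat=\tfrac12(p+1)pn(n-1),\quad
E_1=(p+1)\sum_{j<N}(j-j^\flat)=\tfrac12(p^2-1)pn^2.
$$

\begin{Prop}\label{Pr-det}
We have
$$
\det M_{<<}=p^{-E_0}\,h(\kappa)\prod_{\ell\in\cL_N}(\kappa-\ell)^{\mu(\ell)},
$$
where $h$ is analytic with $|h(\kappa)|=1$ for $|\kappa|<p^{3/4}$. For $\ell\in\cL_N$ the corank of $M_{<<}(\ell)$ is $\mu(\ell)$.
\end{Prop}

\begin{proof}
For a right weight $\ell$ we have $(A_0)_{<<}=0$, so $V_{<<}(\ell)$ has rank at most $\ell+1$ by \eqref{Eq-R}. Let $\ell$ be a left weight. If $f$ has degree at most $\ell-N$ and $Rf=0$, then $V(\ell)f=-A_0f$ involves only degrees $\ge N$. These $f$ form a space of dimension at least $(p+1)(\ell+1-N)-(\ell+1)$. In both cases the corank is at least $\mu(\ell)$, and so is the order of vanishing of the determinant. Hence the displayed formula defines an analytic function $h$.

Let $\beta\in\{1,\dots,p-1\}$ be congruent to $k+1-N$ modulo $p-1$. We claim that
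\begin{equation}\label{Eq-counts}
\sum_\ell\mu(\ell)=E_1,\qquad\sum_\ell\mu(\ell)\,v(\ell+1-N)=E_0+N(p-\beta).
\end{equation}
Put $y=\ell+1-N$ and $x_+=\max\{x,0\}$. The function $\mu$, extended by zero, is
$$
(p^2n-y)_+-(p+1)(pn-y)_++p(n-y)_+ .
$$
For a positive integer $x$ let $\Phi_0(x)=\sum(x-y)_+$ and $\Phi_1(x)=\sum(x-y)_+v(y)$, where $y>0$ runs through the class of $\beta$ modulo $p-1$. The substitution $y=py'$ gives $\Phi_1(px)=p\Phi_0(x)+p\Phi_1(x)$. Moreover
$$
\Psi(x):=\Phi_0(px)-\Phi_0(x)=\int_x^{px}\Big(\Big\lfloor\frac{\tau-\beta}{p-1}\Big\rfloor+1\Big)d\tau=\frac{p+1}2x^2+\Big(\frac{p-1}2-\beta\Big)x,
$$
because the length of the interval is a multiple of $p-1$. The two sums in \eqref{Eq-counts} are $\Psi(pn)-p\Psi(n)$ and $p\Psi(n)$. The claim follows.

By Lemma \ref{Le-Q} (a) we have $|\det M_{<<}|_\rho\le\rho^{E_1}p^{E_0}$. Thus the first identity in \eqref{Eq-counts} gives $|h|\le1$ on the open disc. It now suffices to show that $|h(N-1)|=1$.

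At $\kappa=N-1$, the $(s,t)$-block of $M_{<<}$ is, up to a common sign, $\omega(c_{st})^\beta$ times the action of $\xi_t^{-1}\xi_s\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)\in\SL_2(\ZZ_p)$ on the polynomials of degree less than $N$. Hence $\det M_{<<}(N-1)$ is a unit times $(\det\mathsf J)^N$, where $\mathsf J=(\omega(c_{st})^\beta)$ has zero diagonal. By the second identity in \eqref{Eq-counts} we must show that $v(\det\mathsf J)=p-\beta$.

For $\beta=p-1$ we have $\det\mathsf J=\pm p$. Let $\beta<p-1$. For $s\ne s'$ the quotients $c_{st}/c_{s't}$ with $t\ne s,s'$ run through $\FF_p^\times$ modulo $p$. By orthogonality of characters $p\mathsf J^{-1}$ is integral, so the elementary divisors of $\mathsf J$ are $1$ or $p$. Modulo $p$ we have $\mathsf J\equiv(c_{st}^\beta)$. This matrix has rank $\beta+1$ by the binomial theorem, since a non-zero binary form of degree $\beta$ cannot vanish on $\mathbb P^1(\FF_p)$. Thus $v(\det\mathsf J)=p-\beta$.
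\end{proof}

\begin{Cor}\label{Co-det}
Let $\ell\in\cL_N$.

\smallskip
(a) The matrix $V_{<<}^{-1}$ has a simple pole at $\ell$. If a vector $g(\kappa)$ is regular at $\ell$ and $g(\ell)$ lies in the image of $V_{<<}(\ell)$, then $V_{<<}^{-1}g$ is regular at $\ell$. The same holds for the transpose.

\smallskip
(b) If $\ell$ is a right weight, then $V_{<<}(\ell)$ has rank $\ell+1$.

\smallskip
(c) If $\ell$ is a left weight, then the restriction of $R$ to the vectors of degree at most $\ell-N$ has the same image as $R$ and the same kernel as $V_{<<}(\ell)$.
\end{Cor}

\begin{proof}
The corank equals the order of vanishing of the determinant, so the elementary divisors of $V_{<<}$ at $\ell$ are $1$ and $\kappa-\ell$. This gives (a). Parts (b) and (c) say that the corank estimates in the preceding proof are equalities.
\end{proof}

\section{The Schur transform}

We define a rational function $\gamma=\gamma_N$ and a matrix $\Sigma=\Sigma_N$ of meromorphic functions by
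\begin{gather*}
\gamma=p^{N-n}\prod_{\ell\text{ right}}(\kappa-\ell)\prod_{\ell\text{ left}}(\kappa-\ell)^{-1},\\
\Sigma=\begin{pmatrix}\gamma V_{<<}^{-1}&-V_{<<}^{-1}V_{<>}\\V_{><}V_{<<}^{-1}&\gamma^{-1}(V_{>>}-V_{><}V_{<<}^{-1}V_{<>})\end{pmatrix}.
\end{gather*}
We call $\Sigma$ the \emph{Schur transform} of $V$. Its poles lie in $\cL_N$, and
\begin{equation}\label{Eq-Schur}
Vf=\gamma y\quad\Longleftrightarrow\quad(f_<,y_>)=\Sigma(y_<,f_>).
\end{equation}
Let $\delta_j=j-N$ for $j\ge N$ and $\delta_j=N-1-j$ for $j<N$. For an entry $\Sigma_{ab}$ we write $\delta=\delta_a+\delta_b$.

\subsection{Gauss norms}

\begin{Lemma}\label{Le-Gauss}
The number $-\log_p|\Sigma_{ab}|_1$ is at least
$$
(\delta-1)/2-\lfloor\delta/5\rfloor-\lfloor(\delta+1)/16\rfloor .
$$
It is at least $0$ if $\delta=0$, and at least $(\delta+1)/2$ if $a<N\le b$.
\end{Lemma}

\begin{proof}
Let $G=M_{<<}^{-1}$, $X=M_{><}G$, $Y=GM_{<>}$, and $S=M_{>>}-M_{><}GM_{<>}$. Let $\tilde G,\tilde Y,\tilde S$ be their analogues for $MQ$. Then
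$$
G=Q_{<<}\tilde G,\qquad Y=(Q_{<<}\tilde Y-Q_{<>})Q_{>>}^{-1},\qquad S=\tilde SQ_{>>}^{-1}.
$$
After rescaling rows and columns as in Lemma \ref{Le-Q} (a), the matrix $MQ$ is integral for $|\cdot|_\rho$. By Proposition \ref{Pr-det} its upper left block then has unit determinant. Hence
$$
|\tilde G_{ab}|_1\le|b!/a^\flat!|,\qquad|\tilde Y_{ab}|_\rho\le\rho^{a^\flat-b^\flat}|b^\flat!/a^\flat!|,\qquad|\tilde S_{ab}|_1\le|b^\flat!/a!|.
$$
By Lemma \ref{Le-Q} (b) we get $|Y_{ab}|_1\le1$ and
$$
|G_{ab}|_1\le p^{\epsilon\delta_a}|b!/a^\flat!|,\quad|Y_{ab}|_1\le p^{\epsilon(b-a)}|b^\flat!/a^\flat!|,\quad|S_{ab}|_1\le p^{\epsilon\delta_b}|b^\flat!/a!|.
$$

We remove the factorials by a symmetry. Let $\Theta$ be diagonal with $\Theta_j=\binom\kappa j$. By \eqref{Eq-M} we have
$$
\sum_{a,b}(M_{ab})_{st}\Theta_b\,x^a(-y)^b=(g_{21}-g_{22}x-g_{11}y+g_{12}xy)^\kappa .
$$
As $k$ is even, the right side is unchanged under $(g,x,y)\mapsto(g^{-1},-y,-x)$. Thus $M\Theta$ is symmetric, and therefore
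$$
G_{ab}={}^tG_{ba}\Theta_a/\Theta_b,\qquad X_{ab}={}^tY_{ba}\Theta_a/\Theta_b,\qquad S_{ab}={}^tS_{ba}\Theta_a/\Theta_b .
$$
Since $|\Theta_a/\Theta_b|_1=|b!/a!|$, we obtain
$$
|G_{ab}|_1\le p^{-b^\flat+\epsilon\delta_b},\qquad|X_{ab}|_1\le p^{a^\flat-b^\flat+\epsilon(\delta+1)},\qquad|S_{ab}|_1\le p^{a^\flat+\epsilon\delta_a}.
$$
These functions are defined over $\QQ_p$, so the exponents can be rounded down. The entries of $\Sigma$ are
$$
\gamma p^{-(a+b)/2}G_{ab},\quad-p^{(\delta+1)/2}Y_{ab},\quad p^{(\delta+1)/2}X_{ab},\quad\gamma^{-1}p^{(a+b)/2}S_{ab}.
$$
We have $|\gamma|_1=p^{n-N}$. Moreover $j^\flat=n+\delta_j^\flat$ for $j\ge N$ and $j^\flat=n-1-\delta_j^\flat$ for $j<N$. This gives the lower bound $\delta/2-\delta^\flat-\lfloor\epsilon\delta\rfloor$ in the diagonal blocks and $(\delta-1)/2-\delta^\flat-\lfloor\epsilon(\delta+1)\rfloor$ in the lower left block. As $p\ge5$, all assertions follow, except the bound $0$ for $\Sigma_{N,N-1}$.

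By Corollary \ref{Co-poles} below, whose proof does not use this lemma, $Y_{N-1,N}$ has no pole. It differs from $\tilde Y_{N-1,N}$ by the constant $Q_{N-1,N}$, which is divisible by $pn$ because $\theta_t\equiv z^p-z$. For $\rho>1$ the maximum principle gives $|\tilde Y_{N-1,N}|_1\le|n|/\rho$, hence $|Y_{N-1,N}|_1\le|pn|=|N|$. Therefore $|X_{N,N-1}|_1\le1$.
\end{proof}

\subsection{Removing a pole}

Let $\ell\in\cL_N$. If $\ell$ is a right weight, we put
$$
A_1=-V(\ell)(1-\Pi),\qquad A=A_0+A_1,\qquad\ba=A/\gamma .
$$
Then $\ba_{<<}=0$ and $\|A_1\|\le p^{-(\ell+1)/2}$. We define
\begin{equation}\label{Eq-right}
\Sigma'=\begin{pmatrix}1&0\\\ba_{><}&1\end{pmatrix}\Sigma\begin{pmatrix}1&-\ba_{<>}\\0&1\end{pmatrix}+\begin{pmatrix}0&0\\0&\ba_{>>}\end{pmatrix}.
\end{equation}
By \eqref{Eq-Schur} this is the Schur transform of $V+A$. If $\ell$ is a left weight, we put $\ba=\gamma p^{-\ell}A_0$. Then $\ba_{>>}=0$, and we define
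\begin{equation}\label{Eq-left}
\Sigma'=\begin{pmatrix}1&\ba_{<>}\\0&1\end{pmatrix}\Sigma\begin{pmatrix}1&0\\-\ba_{><}&1\end{pmatrix}+\begin{pmatrix}\ba_{<<}&0\\0&0\end{pmatrix}.
\end{equation}
In both cases the products involve only finite sums, $\ba$ has a simple pole at $\ell$, and the same formula with $-\ba$ recovers $\Sigma$ from $\Sigma'$.

\begin{Lemma}\label{Le-regular}
The matrix $\Sigma'$ is regular at $\ell$.
\end{Lemma}

\begin{proof}
Let $\ell$ be a right weight and let $V'=V+A$. Then $V'(\ell)=A_0R\Pi$ has the same rank as its block $V'_{<<}(\ell)=V_{<<}(\ell)$. By Corollary \ref{Co-det} the matrices $V_{<<}^{-1}V'_{<>}$ and $V'_{><}V_{<<}^{-1}$ are regular. The rows of degree less than $N$ span the row space of $V'(\ell)$, so $V'_{>>}-V'_{><}V_{<<}^{-1}V'_{<>}$ vanishes at $\ell$. As $\gamma$ has a simple zero, $\Sigma'$ is regular.

Let $\ell$ be a left weight, so that $1/\gamma$ has a simple zero. Write $g=Vf=\gamma y$ and $f'=f+p^{-\ell}A_0g$. Then $\Sigma'$ maps $(y_<,f'_>)$ to $(f'_<,y_>)$.

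First let $y_<=0$ and let $f'_>=f_>$ be constant. Then $f$ has at most a simple pole, with residue $f^*$ in the kernel of $V_{<<}(\ell)$. Hence $y$ is regular. By Corollary \ref{Co-det} (c) the residue of $g$ is $-A_0f^*$, so $f'$ is regular.

Next let $f'_>=0$ and let $g_<$ be constant. We must show that $f'$ and $y$ vanish at $\ell$. By Corollary \ref{Co-det} (c) there is a vector $f^1$ of degree at most $\ell-N$ such that $f^0=f^1-p^{-\ell}A_0g_<$ satisfies $Rf^0=0$. Then $f^0_>=f_>$ and $(V(\ell)f^0)_<=-(A_0f^0)_<=g_<$. By Corollary \ref{Co-det} (a) the vector $f_<=V_{<<}^{-1}(g_<-V_{<>}f_>)$ is regular, and $f(\ell)-f^0$ lies in the kernel of $V_{<<}(\ell)$. Thus $y(\ell)=0$, and \eqref{Eq-R} gives $f'(\ell)=Rf(\ell)=0$.
\end{proof}

We say that a degree $j$ \emph{faces} the right weights if $j\ge N$, and the left weights if $j<N$.

\begin{Cor}\label{Co-poles}
Let $\ell\in\cL_N$.

\smallskip
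(a) If neither $a$ nor $b$ faces $\ell$, then $\Sigma_{ab}$ is regular at $\ell$.

\smallskip
(b) If exactly one of them, say $j$, faces $\ell$, then $\Sigma_{ab}$ has at most a simple pole, and it is regular unless $u(\ell)\le\delta_j$.

\smallskip
(c) If both face $\ell$, then the pole has order at most $2$. There is a pole only if $u(\ell)\le\delta+1$, and a double pole only if $u(\ell)\le\min\{\delta_a,\delta_b\}$.
\end{Cor}

\begin{proof}
In a non-zero entry of $\ba_{<>}$ or $\ba_{><}$, the index $j$ which faces $\ell$ has $\delta_j\ge u(\ell)$. In a non-zero entry of a diagonal block of $\ba$, both indices face $\ell$ and $\delta+1\ge u(\ell)$. Now express $\Sigma$ through $\Sigma'$.
\end{proof}

\section{Tame truncations}

Let $\Lambda\ge5$ be an integer and assume that $k\ge p^\Lambda$. Let $J$ be the least integer with $p^J\ge200\Lambda$, and let $H=(p-1)p^J/2$. Then $J\le\Lambda$ and $400\Lambda\le H\le100p^2\Lambda$. We choose $N_1\in p\ZZ$ such that $2N_1-k-1$ differs from $H$ by at most $p$.

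\begin{Defn}
A \emph{cut} is a positive integer $N\equiv N_1$ modulo $H$ with $(p+1)N\le p^\Lambda$. A matrix is \emph{tame} for $N$ if all its entries have absolute value at most $1$, and those with $a<N\le b$ or with $\max\{\delta_a,\delta_b\}\ge30$ have absolute value at most $p^{-1/2}$.
\end{Defn}

The choice of $N_1$ keeps the weights congruent to $k$ away from $2N$. Indeed, let $N$ be a cut and let $1\le j\le J$. Then $H$ is an odd multiple of $(p-1)p^j/2$. Order the right weights, or the left weights, with $p^j\mid k-\ell$ by increasing $u(\ell)$. Then the $\nu$-th of them satisfies
\begin{equation}\label{Eq-far}
u(\ell)\ge(2\nu-1)(p-1)p^j/2-p .
\end{equation}

\begin{Prop}\label{Pr-tame}
Let $N$ be a cut. Let $\kappa\in\CC_p$ satisfy $v(\kappa-k)\ge J$, and $v(\kappa-\ell)\le\Lambda$ for all $\ell\in\cL_N$. Then $\Sigma(\kappa)$ is tame.
\end{Prop}

\begin{proof}
Consider the sums of $v(\kappa-\ell)$ over the right weights and over the left weights with $u(\ell)\le x$. Let $L(x)$ be the larger one. If $\nu_j(x)$ counts the terms of this sum with $p^j\mid k-\ell$, then
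$$
L(x)\le\nu_1(x)+\cdots+\nu_J(x)+\Lambda\nu_J(x).
$$
By \eqref{Eq-far} we have $\nu_1(x)\le(x+15)/20$, $\nu_j(x)\le x/(2\cdot5^j-5)$, and $\nu_J(x)\le x/p^J$. The $\nu_j(x)$ are integers, and $\sum_{j\ge2}(2\cdot5^j-5)^{-1}+1/200<1/30$. Hence
$$
L(x)=0\ \text{ for }x<5,\qquad L(x)\le1\ \text{ for }x<25,\qquad L(x)\le\frac34+\frac x{12}.
$$

If we multiply $\Sigma_{ab}$ by the factors $\kappa-\ell$ prescribed by Corollary \ref{Co-poles}, we get an analytic function with the same Gauss norm. Thus
$$
v(\Sigma_{ab}(\kappa))\ge-\log_p|\Sigma_{ab}|_1-L(\delta+1)-L(\delta/2).
$$
For $\delta=0$ the required bounds follow from Lemma \ref{Le-Gauss}. For $\delta\ge1$ the right side is at least $(\delta-1)/2-\phi(\delta)$, where
$$
\phi(\delta)=\lfloor\delta/5\rfloor+\lfloor(\delta+1)/16\rfloor+L(\delta+1)+L(\delta/2).
$$
For $\delta\le21$ the function $\phi$ is bounded by a step function which starts at $0$ and jumps at $\delta=4,5,10,15,20$ to the values $1,2,4,6,7$. So $(\delta-1)/2-\phi(\delta)\ge0$ in this range. In general $(\delta-1)/2-\phi(\delta)\ge9\delta/80-11/5$, which is positive for $\delta\ge22$ and exceeds $1/2$ for $\delta\ge30$. For $a<N\le b$, Lemma \ref{Le-Gauss} improves these bounds by $1$.
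\end{proof}

There is at most one integer $\ell_0\in[0,p^\Lambda)$ with $\ell_0\equiv k$ modulo $(p-1)p^{\Lambda+1}$. If it exists we put $\eta=v(k-\ell_0)-\Lambda$, and otherwise $\eta=0$. For a cut $N$ let $\varepsilon_N=1$ if $\ell_0$ is a right weight, $\varepsilon_N=-1$ if $\ell_0$ is a left weight, and $\varepsilon_N=0$ in all other cases.

\begin{Prop}\label{Pr-at-k}
Let $N$ be a cut.

\smallskip
(a) The integer $v(\gamma_N(k))$ differs from $N+\varepsilon_N\eta$ by at most $3\Lambda$.

\smallskip
(b) If $\varepsilon_N\ne0$, then the matrix $\Sigma'(k)$ formed with $\ell=\ell_0$ is tame.

\smallskip
(c) If $\varepsilon_N=0$, or if $\varepsilon_N\,(\ell_0/2-v(\gamma_N(k)))>0$, then $\Sigma(k)$ is tame.
\end{Prop}

\begin{proof}
The right weights form a progression of length $N$ and difference $p-1$. So the number of them with $p^j\mid k-\ell$ differs from $N/p^j$ by less than $1$. The same holds for the left weights with $n$ in place of $N$. Let $v_0$ be obtained from $v(\gamma(k))$ by replacing each $v(k-\ell)$ with $\min\{v(k-\ell),\Lambda\}$. Then $v_0$ is within $2\Lambda$ of $(N-n)\sum_{j=0}^\Lambda p^{-j}$, which is within $1$ of $N$. As $v(\gamma(k))=v_0+\varepsilon_N\eta$, we get (a).

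If $\varepsilon_N=0$, then Proposition \ref{Pr-tame} applies with $\kappa=k$. Let $\varepsilon_N\ne0$. The disc $v(\kappa-\ell_0)\ge\Lambda$ contains $k$, and it contains no element of $\cL_N$ other than $\ell_0$. By Lemma \ref{Le-regular} the matrix $\Sigma'$ is analytic on it. We have
$$
-\log_p\|\ba(\kappa)\|=\varepsilon_N\,(\ell_0/2-v(\gamma(\kappa))).
$$
On the circle $v(\kappa-\ell_0)=\Lambda$ we have $v(\gamma(\kappa))=v_0$. As $u(\ell_0)\ge p^J\ge200\Lambda$ by \eqref{Eq-far}, it follows that $\|\ba\|\le p^{-1}$ there. On this circle $\Sigma$ is tame by Proposition \ref{Pr-tame}, and hence so is $\Sigma'$. The maximum principle gives (b). Under the second assumption of (c) we have $\|\ba(k)\|\le p^{-1}$, so (c) follows from (b).
\end{proof}

\section{Spectral projectors}

We keep the notation of the previous section and now write $\gamma=\gamma_N(k)$.

\begin{Defn}
A cut $N$ has \emph{type I} if it satisfies the assumption of Proposition \ref{Pr-at-k} (c). Then we put $\cE_N=[N,\infty)$, and $P_N$ is the spectral projector of $U_i$ on $S_\bk$ for the eigenvalues $\lambda$ with $|\lambda|\le|\gamma|$.

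A cut $N$ has \emph{type II} if $\varepsilon_N=1$ and $v(\gamma)>\ell_0/2$. Then we put $\cE_N=[N,\ell_0-N]$, and $P_N$ is the spectral projector for the eigenvalues with $|\lambda-p^{\ell_0/2}|\le|\gamma|$ or $|\lambda+p^{\ell_0/2}|\le|\gamma|$.

In both cases the finite endpoints of $\cE_N$ are called the \emph{walls} of $N$.
\end{Defn}

The sets of eigenvalues are Galois stable, so $P_N\in\QQ_p[U_i]$. From now on $g_j$ denotes the component of degree $j$ of a vector $g$.

\begin{Prop}\label{Pr-proj}
Let $N$ be a cut of type I or II. Then $\|P_N\|\le1$. If $g\in S_\bk$ has norm at most $1$ and $j$ has distance more than $30$ from the walls of $N$, then
$$
(\overline{P_Ng})_j=\begin{cases}\bar g_j&\text{if }j\in\cE_N,\\0&\text{otherwise.}\end{cases}
$$
If $N$ has type I, then also $\|U_iP_N\|\le|\gamma|$.
\end{Prop}

The proof estimates the resolvent at the generic point of a disc. Let $\Omega$ be the completion of $\CC_p(\tau)$ for the Gauss norm of radius $1$; its residue field is $\bar\FF_p(\bar\tau)$. For a rational function $\phi\in\CC_p(\lambda)$ and $c\in\CC_p$ we have
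\begin{equation}\label{Eq-residue}
\Big|\sum_{|\lambda_0-c|\le|\gamma|}\operatorname{Res}_{\lambda_0}\phi\Big|\le|\gamma|\cdot|\phi(c+\gamma\tau)|.
\end{equation}
Indeed, the sum is the coefficient of $(\lambda-c)^{-1}$ in the Laurent expansion of $\phi$ on a thin annulus just outside the disc.

\begin{Lemma}\label{Le-generic}
Let $f$ and $y$ be vectors in $S_\bk^\dagger\hat\otimes\Omega$ of norm at most $1$ such that $(f_<,y_>)=\Xi(y_<,f_>)$ for a tame matrix $\Xi$ over $\CC_p$.

\smallskip
(a) We have $\bar f_j=0$ for $j<N-30$ and $\bar y_j=0$ for $j\ge N+30$.

\smallskip
(b) Let $\sigma\in\bar\FF_p(\bar\tau)$ be non-constant. If $\sigma\bar f_j=(\bar B\bar y)_j$ for all $j<N+30$, then $\bar y=0$.
\end{Lemma}

\begin{proof}
Part (a) is immediate from tameness. The operators $\bar B$ and $\bar\Xi$ preserve the exponents of the other variables. Hence their restrictions to the degrees $j<N+30$ are direct sums of finite matrices over $\bar\FF_p$, and no product of them has the eigenvalue $\sigma$. As $\bar\Xi_{<>}=0$, we have $\bar B\bar y_<=\sigma\bar\Xi_{<<}\bar y_<$. Since $\bar B^{-1}\bar\Xi_{<<}$ does not have the eigenvalue $\sigma^{-1}$ either, we get $\bar y_<=0$. The matrix $\bar\Xi_{>>}$ involves only degrees less than $N+30$. Thus $\sigma\bar y_>=\bar\Xi_{>>}\bar B\bar y_>$, and $\bar y_>=0$.
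\end{proof}

\begin{proof}[Proof of Proposition \ref{Pr-proj} for type I]
Let $\lambda=\gamma\tau$. For a non-zero $g\in S_\bk$ let $f=\lambda(\lambda-U_i)^{-1}g$ and $y=V(k)f/\gamma$. Then
$$
\tau f-By=\tau g,
$$
and Lemma \ref{Le-generic} applies with $\Xi=\Sigma(k)$. We scale $g$ so that $\max\{\|f\|,\|y\|,\|g\|\}=1$. If $\bar g=0$, the lemma gives $\bar y=0$ and then $\bar f=0$, which is absurd. Hence $\|g\|=1$. Part (a) of the lemma gives $\bar f_j=0$ for $j<N-30$ and $\bar f_j=\bar g_j$ for $j>N+30$. The vectors $P_Ng$ and $U_iP_Ng$ are the sums of the residues of $f/\lambda$ and of $f$ in the disc $|\lambda|\le|\gamma|$. All assertions follow from \eqref{Eq-residue}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pr-proj} for type II]
We write $\ell=\ell_0$. Let $c$ be one of $\pm p^{\ell/2}$, and put
$$
\lambda=c+\gamma\tau,\qquad b=\lambda-c^2/\lambda .
$$
As $|\gamma|<|c|$, the quotient $b/\gamma$ is a unit with residue $\sigma=2\bar\tau$. For a non-zero $g\in S_\bk$ let $f=b(\lambda-U_i)^{-1}g$ and $y=(V(k)+A)f/\gamma$. Lemma \ref{Le-generic} applies with $\Xi=\Sigma'(k)$, and we have
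$$
\lambda f+BAf=\gamma By+bg .
$$
We scale $g$ so that $\max\{\|f\|,\|y\|,\|g\|\}=1$.

We have $\ell/2-N\ge99\Lambda$ by \eqref{Eq-far}, so Proposition \ref{Pr-at-k} (a) gives
$$
v((k-\ell)c)=\eta+\Lambda+\ell/2>N+\eta+3\Lambda\ge v(\gamma).
$$
By Lemma \ref{Le-B} (b) we can therefore replace $BAf$ with $B_0Af$, up to an error of norm less than $|\gamma|$. Now apply $1-\Pi$. This kills $B_0A_0f$, and $A_1=A_1(1-\Pi)$ has norm less than $|\lambda|$. Hence $\|(1-\Pi)f\|\le|\gamma/c|<1$, and so $\|A_1f\|<|\gamma|$. With $W=B_0A_0$ we obtain
$$
(\lambda+W)\Pi f=\Pi(\gamma By+bg),
$$
again up to an error of norm less than $|\gamma|$. We multiply by $(\lambda-W)/(\lambda b)$ and use $W^2=c^2\Pi$. Let $\iota$ be the reduction of $W/c$. It is an involution on the degrees at most $\ell$ which exchanges the degrees $j$ and $\ell-j$. As $\bar y$ is supported in degrees less than $N+30$, we get
\begin{equation}\label{Eq-folded}
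\bar f=(1-\iota)(\sigma^{-1}\bar B\bar y+\Pi\bar g).
\end{equation}

The vector $\iota\bar B\bar y$ is supported in degrees greater than $\ell-N-30$, and $\ell-N-30>N+30$. So if $\bar g=0$, then Lemma \ref{Le-generic} (b) gives $\bar y=0$, and \eqref{Eq-folded} gives $\bar f=0$, which is absurd. Hence $\|g\|=1$.

For $N+30<j<\ell-N-30$ we have $\bar f_j=((1-\iota)\Pi\bar g)_j$ by \eqref{Eq-folded}. For $j<N-30$ we have $\bar f_j=0$. As $\iota\bar f=-\bar f$, the same holds for $j>\ell-N+30$. Let $P_c$ be the spectral projector for the disc $|\lambda-c|\le|\gamma|$. Then $P_cg$ is the sum of the residues of $f/b$ in this disc. The only pole of $1/b=\lambda/(\lambda^2-c^2)$ there is $c$, with residue $1/2$. By \eqref{Eq-residue} we get $\|P_c\|\le1$. Moreover, away from the walls $(\overline{P_cg})_j$ equals $\frac12((1-\iota)\Pi\bar g)_j$ for $j\in\cE_N$ and $0$ otherwise. Replacing $c$ with $-c$ changes the sign of $\iota$. As $P_N=P_c+P_{-c}$, the proposition follows.
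\end{proof}

\section{Proofs of the main results}

\subsection{The decomposition}\label{Se-blocks}

Given $\alpha\ge0$, let $\Lambda\ge5$ be the least integer with $p^\Lambda\ge(p+1)^2(\alpha+300p^2\Lambda)$. Then $\Lambda$ and $H$ are bounded by a constant, depending only on $p$, times $\log(\alpha+2)$. We assume that $k_i\ge p^\Lambda$ for all $i$, and at first we keep $i$ fixed.

Let $N^0$ be the least cut greater than $\alpha+H$. If $\ell_0$ exists and $\ell_0+1<(p+1)N^0$, let $N^*$ be the least cut greater than $(p+1)N^0$. Otherwise let $N^*=N^0$. These cuts exist by the choice of $\Lambda$. In both cases $\varepsilon_{N^*}=0$, so $N^*$ has type I, and Propositions \ref{Pr-at-k} (a) and \ref{Pr-proj} give
\begin{equation}\label{Eq-tail}
\|U_iP_{N^*}\|\le p^{3\Lambda-N^*}<p^{-\alpha}.
\end{equation}
From now on we use only cuts $N\le N^*$. If $\ell_0$ does not exist, then the references to it below should be ignored.

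\begin{Lemma}\label{Le-walls}
Every point of $[0,N^*]$ lies within $4H$ of $0$, of $\ell_0/2$, or of a wall.
\end{Lemma}

\begin{proof}
It suffices to prove this for each cut $N$, with $3H$ in place of $4H$. We can assume that $N$ has neither type.

If $\varepsilon_N=1$, then $v(\gamma_N(k))=\ell_0/2$. In this case either $N\le H$, or $N-H$ has type I by Proposition \ref{Pr-at-k} (a).

If $\varepsilon_N=-1$, then $v(\gamma_N(k))\le\ell_0/2$, so $N\le\ell_0/2+\eta+3\Lambda$. We can assume that $N>\ell_0/2+3H$. Let $N'$ be the cut with
$$
\ell_0-N+H<N'\le\ell_0-N+2H .
$$
Then $2N'<\ell_0$. As $(p+1)N<p(\ell_0+1)$, we also have $(p+1)N'>\ell_0+1$. Thus $\varepsilon_{N'}=1$, and
$$
v(\gamma_{N'}(k))\ge N'+\eta-3\Lambda>\ell_0/2+H-6\Lambda>\ell_0/2 .
$$
Hence $N'$ has type II, and its wall $\ell_0-N'$ lies within $2H$ of $N$.
\end{proof}

Consider the products $Z=\prod_NZ_N$ over all cuts of type I or II, where $Z_N\in\{P_N,1-P_N\}$ and $Z_{N^*}=1-P_{N^*}$. We call them the \emph{atoms} at $i$. They are mutually orthogonal idempotents of norm at most $1$, and their sum is $1-P_{N^*}$.

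\begin{Lemma}\label{Le-atoms}
For each atom $Z$ there is a set $\mathcal J$ of at most $21H$ integers such that $\bar g_j=0$ for all $j\notin\mathcal J$ and all $g\in ZS_\bk$ with $\|g\|\le1$.
\end{Lemma}

\begin{proof}
Let $\mathcal J$ be the set of those $j\ge0$ with the following property: for each $N$ whose walls have distance more than $30$ from $j$, we have $j\in\cE_N$ if and only if $Z_N=P_N$. As $g=Z_Ng$ for each $N$, Proposition \ref{Pr-proj} gives $\bar g_j=0$ for $j\notin\mathcal J$. The cut $N^*$ shows that $\mathcal J\subseteq[0,N^*+30]$.

Suppose that $j,j'\in\mathcal J\cap[0,N^*]$ lie on the same side of $\ell_0/2$ and that $j'-j>10H$. By Lemma \ref{Le-walls}, applied to their midpoint, some cut $N$ has a wall between $j$ and $j'$ at distance more than $H$ from both. If $N$ has a second wall, it is the mirror image of the first in $\ell_0/2$, so it is no closer to $j$ or $j'$. Exactly one of $j,j'$ lies in $\cE_N$, which contradicts the definition of $\mathcal J$. Hence $\#\mathcal J\le2(10H+1)+30\le21H$.
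\end{proof}

\begin{proof}[Proof of Theorem \ref{Th-blocks}]
Let $P_i$ be the projector $P_{N^*}$ at $i$. Let $S^{(0)}$ be the image of
$$
1-\prod_i(1-P_i)=\sum_iP_i\prod_{i'<i}(1-P_{i'}).
$$
Let the other $S^{(\nu)}$ be the images of the products of $d$ atoms, one at each $i$. Then (a) is clear, and (b) follows from \eqref{Eq-tail}. By Lemma \ref{Le-atoms}, the reduction of the unit ball of $S^{(\nu)}$ involves at most $(21H)^d$ monomials in each of the $r(p+1)^d$ coordinates of \eqref{Eq-ident}. This reduction has the same dimension as $S^{(\nu)}$, since $S_\bk$ has a finite orthonormal basis. Thus $\dim S^{(\nu)}\le r(21(p+1)H)^d$, which proves (c).
\end{proof}

\subsection{Local constancy}\label{Se-constancy}

Let $\alpha\ge0$ be rational. We extend scalars to the completion of $\CC_p(T)$ for the Gauss norm with $|T|=p^\alpha$.

\begin{Prop}\label{Pr-resolvent}
For every weight $\bk$ the operator $1-TU$ on $S_\bk^\dagger$ is invertible, and $\|(1-TU)^{-1}\|\le p^{\alpha r_\alpha}$.
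\end{Prop}

\begin{proof}
Assume first that all $k_i$ are large. On $S^{(0)}$ we have $\|TU\|<1$. On each other $S^{(\nu)}$ the polynomial $\det(1-TU)$ has constant term $1$, so its Gauss norm is at least $1$. Cramer's rule in an orthonormal basis bounds the inverse there by $p^{\alpha\dim S^{(\nu)}}$. By Theorem \ref{Th-blocks} we get $\|(1-TU\Pi_\bk)^{-1}\|\le p^{\alpha r_\alpha}$.

For arbitrary $\bk$ let $k_i'=k_i+2(p-1)p^m$. By Lemma \ref{Le-standard} (b) and (c), the operators $U\Pi_{\bk'}$ of weight $\bk'$ converge in norm to the operator $U$ of weight $\bk$ as $m\to\infty$. The bound passes to the limit.
\end{proof}

\begin{Thm}\label{Th-lattice}
Let $\Gamma\subset\bG$ be an arbitrary cocompact lattice. There is a constant $C$ such that the slope $\alpha$ parts of $S_\bk^\dagger(\Gamma)$ and $S_{\bk'}^\dagger(\Gamma)$ have the same dimension whenever $\bk\equiv\bk'$ modulo $2(p-1)p^m$ with $m\ge C(\alpha+1)(\log(\alpha+2))^d$.
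\end{Thm}

\begin{proof}
We can assume that $\alpha$ is rational. The group $\Gamma$ is finitely generated and linear in characteristic zero. By Selberg's lemma it has a torsion free normal subgroup $\Gamma'$ of finite index. Let $e=v([\Gamma:\Gamma'])$, and let $r_\alpha$ be formed with $\Gamma'$. Averaging over $\Gamma/\Gamma'$ gives a projector $\pi$ of $S_\bk^\dagger(\Gamma')$ onto $S_\bk^\dagger(\Gamma)$, which commutes with $U$ and has norm at most $p^e$. Let $\pi'$ and $U'$ be the operators of weight $\bk'$, viewed on the same space by \eqref{Eq-ident}. Proposition \ref{Pr-resolvent} and Lemma \ref{Le-standard} (c) give
$$
\|(1-T\pi U)^{-1}\|\le p^{e+\alpha r_\alpha},\qquad\|T\pi U-T\pi'U'\|\le p^{e+\alpha-m}.
$$

Let $m>\alpha(r_\alpha+1)+2e$. Then $1-T\pi'U'=(1-T\pi U)(1-K)$ for a compact operator $K$ with $\|K\|<1$. Fredholm determinants are multiplicative \cite{Se}, and $|\det(1-K)-1|<1$. Hence
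$$
|\det(1-T\pi'U')-\det(1-T\pi U)|<|\det(1-T\pi U)|.
$$
So these two entire series have their dominant terms at radius $p^\alpha$ in the same degrees. For each of them, the difference between the largest and the smallest such degree is the multiplicity of the slope $\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th-main}]
As $D$ is totally definite, the adelic double coset space of the given level away from $p$ is a finite union of quotients $\Gamma\backslash\bG$ by cocompact lattices. Thus the theorem follows from Theorem \ref{Th-lattice} and Lemma \ref{Le-standard} (a).
\end{proof}

\begin{proof}[Proof of Corollary \ref{Co-Hilbert}]
Let $D$ be ramified exactly at the infinite places, and take the level given by an Eichler order of level $\mathfrak n$. The Jacquet--Langlands correspondence \cite{JL} identifies $S_\bk$, as a Hecke module, with the space of Hilbert cusp forms in question. The only exception is that for $\bk=0$ one must discard the functions which factor through the reduced norm. These have slope $d$, whereas for $\bk=0$ only slopes $\alpha<1$ are considered.
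\end{proof}

\begin{proof}[Proof of Corollary \ref{Co-denom}]
By Theorem \ref{Th-lattice}, the slope $\alpha$ occurs in $S_{\bk'}(\Gamma')$ for one of finitely many torsion free lattices $\Gamma'$ and for a weight $\bk'$ with arbitrarily large entries. Hence it occurs in some $S^{(\nu)}$ with $\nu\ge1$. The characteristic polynomial of $U$ on this space has coefficients in $\QQ_p$ and degree at most $r_\alpha$, so the denominator of $\alpha$ is at most $r_\alpha$.
\end{proof}

\end{document}
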